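\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\n}{\mathfrak n}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Wave kinetics without random phases]
{The wave kinetic equation without the random phase assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

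\begin{abstract}
We study the lattice NLS equation in dimension $d\ge3$ with a weak Wick-ordered
nonlinearity of any odd degree $p\ge5$. The initial datum is a homogeneous,
gauge-invariant random field with summable cumulants. It may be far from Gaussian,
and its Fourier modes need not have independent phases or amplitudes. We prove that
the energy spectrum of the solution converges to the solution of the wave kinetic
equation on every time interval on which the latter exists in the Wiener algebra.
For these equations this establishes the asymptotic closure predicted by Benney,
Saffman and Newell. We also derive a kinetic equation for the correlation of two
solutions, and use it to show that small perturbations of data with independent
sites grow exponentially in kinetic time. The proof combines packings of spanning
trees in Feynman diagrams with analytic continuation in the coupling constant.
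\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}

{\it The equation.} Let $d\ge3$, $\Lambda=(\Z/L\Z)^d$, and let
$\Lambda^*\subset\T^d=\R^d/2\pi\Z^d$ be the dual lattice. We write
$\hat u(k)=L^{-d/2}\sum_xu(x)e^{-ik\cdot x}$ and $\|u\|^2=\sum_x|u(x)|^2$.
A function $f(k)=\sum_x\check f(x)e^{-ik\cdot x}$ is identified with the operator of
convolution with its {\it kernel} $\check f$. In particular, minus the lattice
Laplacian is $\om(k)=\sum_{j=1}^d(2-2\cos k^j)$. We denote by $A$ and $A_L$ the
Wiener algebras of functions on $\T^d$ and on $\Lambda^*$, with the norm
$\sum_x|\check f(x)|$. The restriction map $A\to A_L$ has norm one, and we omit it
from the notation.

Fix $m\ge3$ and $p=2m-1$. We consider the equation
\be\label{NLS}
i\partial_tu=\om u+\la W(u,\bar u),\qquad u(0)=\xi,\qquad
W(u,v)=e^{-\varrho\partial_u\partial_v}\,u^mv^{m-1},
\ee
where $\xi$ is a homogeneous random field on $\Lambda$ and $\varrho=\E|\xi(0)|^2$.
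Thus $W$ is the Wick-ordered power $|u|^{p-1}u$. In the quintic case it equals
$|u|^4u-6\varrho|u|^2u+6\varrho^2u$. Wick ordering removes the interactions of fewer
than $2m$ waves at the leading order. Equation \eqref{NLS} is Hamiltonian and
conserves $\|u\|$, so its solutions are global. Its kinetic time is
$$T=\la^{-2}.$$

{\it The initial data.} The field $\xi$ depends on $L$. We assume the following.
\begin{itemize}
\item[(H1)] The law of $\xi$ is invariant under translations and under
multiplication by a constant $e^{i\theta}$.
\item[(H2)] There is $B\ge1$ such that for all $L$ and $j\ge1$ the joint cumulants
satisfy
$$
\sum_{x_2,\dots,x_{2j}}\big|\kappa\big(\xi(0),\xi(x_2),\dots,\xi(x_j),
\bar\xi(x_{j+1}),\dots,\bar\xi(x_{2j})\big)\big|\le(Bj)^{Bj}.
$$
\item[(H3)] There is $\n^{in}\in A$ such that
$\big\|\E|\hat\xi|^2-\n^{in}\big\|_{A_L}\to0$ as $L\to\infty$.
\end{itemize}
For example, let $\chi(x)$ be i.i.d.\ and uniform on the unit circle, and let
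$\xi=\check f*\chi$ with $f\in A$. Then (H1)--(H3) hold with $\n^{in}=|f|^2$. The
fourth cumulant of this field is of order one. It correlates the phases of every
quartet of modes with $k_1+k_2=k_3+k_4$ on which $f$ does not vanish. Condition (H2)
also holds for every field with a fixed bound and a fixed range of dependence.

\subsection{The closure problem}

The wave kinetic equation (WKE) is a closed equation for the {\it energy spectrum}
$\E|\hat u(t,k)|^2$. Most of its derivations assume that at $t=0$ the Fourier modes
are Gaussian, or at least have independent uniform phases. Benney and Saffman
\cite{BS} and Benney and Newell \cite{BN} argued that this is unnecessary. According
to them it is enough that the initial cumulants decay in the physical space:
dispersion then erases their effect, and the hierarchy of moments closes by itself.
See \cite{NR} for the place of this claim in wave turbulence. For the lattice NLS
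equation with summable initial cumulants the problem was formulated by Lukkarinen and
Marcozzi \cite{LM}, who gave a formal derivation in the cubic case. In the recent
work \cite{LPV} the closure is taken as an assumption.

The rigorous theory concerns other classes of data. Following results on shorter time
scales \cite{BGHS,CG}, Deng and Hani derived the WKE from the cubic NLS equation in
dimension $d\ge3$, first for short kinetic times \cite{DH1} and then on the whole
lifespan of the kinetic solution \cite{DH3}. In \cite{DH2} they allow non-Gaussian
amplitudes and mixtures of such ensembles, but the phases of the modes remain
independent. Lukkarinen and Spohn \cite{LS} treat time correlations in a Gibbs state.
That state is stationary, and its higher cumulants vanish as $\la\to0$. For
nonlinearities of higher degree, \cite{DNY} controls the solutions below the critical
time, \cite{dS} studies truncated expansions, and \cite{BBKKS} tests the six-wave WKE
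numerically. We know of no derivation of a nonlinear WKE at the kinetic time for a
deterministic equation with spatially mixing data that stay far from Gaussian.

\subsection{The main result}

{\it The kinetic equation.} Put $\sigma_j=(-1)^{j+1}$ and $c_m=m!\,(m-1)!$. For
$f_1,\dots,f_p\in A$ let
\be\label{M}
\cM_t(f_1,\dots,f_p)(k)=\int_{\sum\sigma_jk_j=k}e^{-it\Omega}\prod_{j=1}^pf_j(k_j),
\qquad\Omega=\sum_{j=1}^p\sigma_j\om(k_j)-\om(k).
\ee
The integral is taken in $k_1,\dots,k_{p-1}$ against the normalized Haar measure.
Define
\be\label{eta}
\begin{split}
\eta(f)&=c_m\int_\R\cM_t(f,\bar f,f,\dots,\bar f,f)\,dt,\\
\gamma(f)&=c_m\sum_{j=1}^p\sigma_j\int_0^\infty\cM_t(f,\dots,f,1,f,\dots,f)\,dt,
\end{split}
\ee
where the function $1$ is the $j$-th argument. By Lemma~\ref{l:M} these are
continuous polynomial maps of $A$, regarded as a real Banach space. The WKE is
\be\label{WKE}
\partial_\tau\n=\eta(\n)-2\,\n\operatorname{Re}\gamma(\n),\qquad\n(0)=\n^{in}.
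\ee
It is an ordinary differential equation in $A$, so it has a unique maximal solution.
With $\n_j=\n(k_j)$, its right-hand side is the usual $2m$-wave collision integral
$$
2\pi c_m\int_{\sum\sigma_jk_j=k}\delta(\Omega)\,\n\,\n_1\cdots\n_p
\Big(\frac1\n-\sum_{j=1}^p\frac{\sigma_j}{\n_j}\Big).
$$

\smallskip
\noindent{\bf Theorem A (Main theorem).} {\it Let $d\ge3$ and $m\ge3$, and assume
(H1)--(H3). There is $c_0=c_0(d,m,B)>0$ with the following property. If \eqref{WKE}
has a solution $\n\in C^1([0,\tau_*];A)$, then under the limit
\be\label{lim}
\la\to0,\qquad\la^{-2}\le L\le\exp(\la^{-c_0}),
\ee
the solution of \eqref{NLS} satisfies}
$$
\sup_{0\le\tau\le\tau_*}\ \sup_{k\in\Lambda^*}
\big|\,\E|\hat u(\tau T,k)|^2-\n(\tau,k)\big|\to0 .
$$

Neither $\tau_*$ nor the cumulants are assumed small. The limit depends on the law of
$\xi$ only through its covariance.

\smallskip
{\it Pairs of solutions.} We obtain Theorem~A as the case $\xi_1=\xi_2$ of a statement
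about two solutions. Call a pair of fields $(\xi_1,\xi_2)$ {\it admissible} if
\begin{itemize}
\item its joint law satisfies (H1), and all its mixed cumulants satisfy (H2);
\item $\E|\xi_1(0)|^2=\E|\xi_2(0)|^2=\varrho$;
\item $\|\E\,\hat\xi_a\overline{\hat\xi_b}-\n^{in}_{ab}\|_{A_L}\to0$ for some
$\n^{in}_{ab}\in A$, where $a,b\in\{1,2\}$.
\end{itemize}
Let $u_a$ solve \eqref{NLS} with the datum $\xi_a$, and consider the system
\be\label{WKE2}
\partial_\tau\n_{ab}=\eta(\n_{ab})-\big(\gamma(\n_{aa})+
\overline{\gamma(\n_{bb})}\big)\n_{ab},\qquad\n_{ab}(0)=\n_{ab}^{in}.
\ee
Its solution obeys $\n_{ba}=\bar\n_{ab}$, and its diagonal entries solve the WKE.

\smallskip
\noindent{\bf Theorem B.} {\it Let $(\xi_1,\xi_2)$ be admissible, and let
\eqref{WKE2} have a solution in $C^1([0,\tau_*];A)$. Then under the limit \eqref{lim}}
$$
\sup_{0\le\tau\le\tau_*}\big\|\,\E\,\hat u_a(\tau T)\overline{\hat u_b(\tau T)}
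-\n_{ab}(\tau)\big\|_{A_L}\to0 .
$$

Closures for two copies of a system are used in physics to describe the loss of
predictability \cite{LK} and chaos at weak coupling \cite{St}. Theorem~B gives the
following rigorous statement of this kind.

\begin{corollary}\label{c:chaos}
Let the $\xi_1(x)$ be i.i.d.\ with a fixed bounded, rotation-invariant law and
$\varrho>0$. Let $\xi_2$ be obtained by resampling each site independently with
probability $\varepsilon$. Then for every $\tau>0$
$$
\lim_{\varepsilon\to0}\ \lim_{\eqref{lim}}\
\frac{\E\|u_1(\tau T)-u_2(\tau T)\|^2}{\E\|\xi_1-\xi_2\|^2}\ \ge\ e^{(p-1)\nu_0\tau},
$$
where $\nu_0=c_m\varrho^{p-1}\int_\R\sum_{x\in\Z^d}|G_t(x)|^{2m}dt>0$ and $G_t$ is the
kernel of $e^{-it\om}$.
\end{corollary}

\noindent{\it What remains open.} We use in an essential way that $m\ge3$ and that the
nonlinearity is Wick-ordered. The cubic equation, which is the example discussed in
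\cite{LM}, is not covered. There one would also have to exploit cancellations between
different diagrams, as in \cite{DH1,DH3}. Nor do we treat $L\ll\la^{-2}$ or equations
in the continuum.

\subsection{Outline of the proof: spanning trees and analytic continuation}

As explained in \cite{DH3}, a bound like (H2) cannot be propagated in time. We use it
only at $t=0$. In Section~\ref{s:diag} we give the two solutions independent complex
coupling constants and expand their correlations in Feynman diagrams. The initial
cumulants appear as additional vertices, which carry no small parameter. The diagrams
are resummed into a Dyson equation whose self-energy is a sum of {\it skeletons}.
This resummation is classical in physics \cite{Wy,MSR}; see \cite{GM} for non-Gaussian
initial states.

The skeletons with two ordinary vertices and no others produce the collision
integral. In Section~\ref{s:est} we show that the sum of all other skeletons, up to
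the order $T^{c_0}$, tends to zero. For this we find three disjoint forests in a
skeleton. Two of them are used to sum over the positions of the vertices, and the
third to integrate over their times. As in \cite{DH1}, long ladders give no power of
$\la$, and the gain is measured by the size of the diagram without them.

In Section~\ref{s:dyson} we solve the truncated Dyson equation for couplings in a
complex neighbourhood of a real segment. In Section~\ref{s:approx} we map the unit
disc into this neighbourhood and expand the solution of \eqref{NLS} in the new
variable. This is a standard way of summing a series outside its disc of convergence;
see \cite{Ba} for partition functions and \cite{Zhu} for differential equations. The
truncated expansion is close to the true solution with high probability, and this
yields Theorem~B.

\smallskip
{\it Notation.} We set $I=[0,\tau_*T]$ and $\br t=\max(1,|t|)$. All $o(1)$ refer to
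the limit \eqref{lim}, and $\la$ is assumed small. The positive constants $C,c$ do
not depend on $\la$, $L$ or on a diagram.

\section{Series expansion: Feynman diagrams and the Dyson equation}\label{s:diag}

\subsection{Two copies with complex couplings}

For $a=1,2$ consider the system
\be\label{cplx}
\partial_tu_a^\pm=\mp i\big(\om u_a^\pm+\la z_aW(u_a^\pm,u_a^\mp)\big),\qquad
u_a^\pm(0)=\xi_a^\pm,
\ee
where $\xi_a^+=\xi_a$ and $\xi_a^-=\bar\xi_a$. For $z_a=1$ its solution is
$(u_a,\bar u_a)$. For now we regard $u_a^\pm$ as formal power series in $z_a$. Their
coefficients are polynomials in $\xi_a^\pm$, and those of $u_a^-$ are conjugate to
those of $u_a^+$. Since $W(u,v)v=W(v,u)u$,
\be\label{mass}
\sum_xu_a^+(t,x)u_a^-(t,x)=\|\xi_a\|^2,\qquad\text{so}\qquad
\E\,u_a^+(t,x)u_a^-(t,x)=\varrho .
\ee

We need one more parameter $z_0\in\C$. Treat the $\xi_a^\pm(x)$ as distinct
indeterminates. Let $\E_{z_0}$ be the linear functional on polynomials in them that
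has the same cumulants as $\E$, except that $z_0\delta_{xy}$ is added to
$\kappa(\xi_a^+(x),\xi_b^-(y))$ for $a\ne b$. It coincides with $\E$ on polynomials of
a single copy. If $F_a$ is a polynomial in $\xi_a^\pm$, the moment--cumulant formula
gives
\be\label{z0}
\partial_{z_0}\E_{z_0}(F_1F_2)\big|_{z_0=0}=\sum_{y}\sum_\pm\E\,
\frac{\partial F_1}{\partial\xi_1^\pm(y)}\,\frac{\partial F_2}{\partial\xi_2^\mp(y)} .
\ee

\subsection{Diagrams}

A {\it leg} has a type (input or output), a charge $\pm$, a copy index $a$, a time and
a site. There are two kinds of vertices.
\begin{itemize}
\item A {\it dynamic vertex} corresponds to a monomial $w_ju^jv^{j-1}$ of $W$, a copy
$a$ and a sign $\pm$. It has $j$ ordered inputs of charge $\pm$, $j-1$ ordered inputs
of charge $\mp$, and one output of charge $\mp$. All its legs have the copy index $a$
and the same time and site. Its weight is $\mp i\la z_aw_j$.
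\item An {\it initial vertex} has $2j\ge4$ unordered outputs at time $0$, with $j$ of
each charge. An output of charge $\pm$, copy $a$ and site $x$ represents
$\xi_a^\mp(x)$. The weight is the cumulant of these $2j$ variables.
\end{itemize}
A {\it diagram} consists of some vertices, two external legs of opposite charges, and
a matching of all legs into edges. An edge joins opposite charges. It joins either two
inputs, or an output and an input of the same copy. The edges of the latter kind,
directed from output to input, must form no directed cycle.

Let $\cX$ be the Banach space, with the supremum norm, of bounded Borel functions
$$
g(t,s)=\begin{pmatrix}K(t,s)&R(t,s)\\ \tilde R(t,s)&0\end{pmatrix},\qquad t,s\in I .
$$
Here $K,R,\tilde R$ are $2\times2$ matrices over $A_L$, indexed by the copies. We
require that $R$ and $\tilde R$ be diagonal, that $R=0$ for $t<s$, and that
$\tilde R=0$ for $t>s$. The first block row and column correspond to inputs, the
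second to outputs. Consider an edge with a $+$ leg at $(t,x)$ and a $-$ leg at $(s,y)$.
Its {\it $g$-value} is the kernel at $x-y$ of an entry of $e^{-i(t-s)\om}g(t,s)$; the
$+$ leg selects the row and the $-$ leg the column.

The free propagator $g^0\in\cX$ has $R^0=1_{t\ge s}$ and $\tilde R^0=1_{t\le s}$,
while $K^0_{ab}$ has the kernel $\E_{z_0}\xi_a^+(x)\xi_b^-(0)$. To evaluate a diagram
we multiply the weights of its vertices and the $g^0$-values of its edges. We then sum
over all sites other than those of the external legs, and integrate over the times of
the dynamic vertices.

The sum of all diagrams with given external legs is the $\mathbf g$-value of a single
edge between these legs, for a certain formal series $\mathbf g$ in $z_1,z_2$ with
coefficients in $\cX$. Iterating the Duhamel formula expresses $u_a^\pm$ as a sum over
ordered trees. The moment--cumulant formula partitions their leaves, and by (H1) only
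blocks of total charge zero contribute. Blocks of size two are the edges between
inputs, and larger blocks are the initial vertices. Hence the upper left block
$\mathbf K$ of $\mathbf g$ satisfies
\be\label{K}
\E_{z_0}\,u_a^+(t,x)u_b^-(t,y)=\check{\mathbf K}_{ab}(t,t;x-y).
\ee

\subsection{Skeletons}

A {\it two-legged graph} is a set of vertices whose legs are matched by the rules
above, except for two free legs. These are a $-$ leg at a vertex $o$ and a $+$ leg at
a vertex $o'$, where $o=o'$ is allowed. We join them by a {\it marked edge} $e_*$. All
graph-theoretic notions refer to the graph with $e_*$. Every vertex has total charge
zero, so every edge cut is even. The graph is a {\it skeleton} if every cut has at
least four edges. A skeleton is {\it reduced} if it has at least two vertices, has no
unmarked loops, and all its dynamic vertices have degree $2m$. Its {\it order} $n$ is
the number of dynamic vertices. A reduced skeleton has $n\ge1$, and it has at most
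$Cn$ edges, since each unmarked edge contains an input.

Let $\Gamma$ be a two-legged graph and $g\in\cX$. Fix the times of the vertices and put
the free legs of $o$ and $o'$ at the sites $x$ and $0$. Let $\check S(x)$ be the
product of the vertex weights and of the $g$-values of the unmarked edges, summed over
all other sites. Define $\Sigma_\Gamma[g]$ as the image of the measure
$e^{i(t_o-t_{o'})\om}S\prod_{v\text{ dynamic}}dt_v$ under the map to
$(t_o,t_{o'})\in I^2$. We place it in the matrix entry selected by the free legs of $o$
and $o'$. Its norm $\|\Sigma_\Gamma[g]\|$ is the total variation with respect to the
norm of $A_L$.

If we follow outputs from any dynamic vertex, we arrive at a free output. Therefore
sums of the $\Sigma_\Gamma$ have the form
$$
\Sigma=\begin{pmatrix}0&\Sigma^A\\ \Sigma^R&\Sigma^K\end{pmatrix},
$$
where $\Sigma^R$ and $\Sigma^A$ are diagonal and are supported in $\{t\ge s\}$ and
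$\{t\le s\}$ respectively. For $g,g'\in\cX$ the product
$(g\Sigma g')(t,s)=\int g(t,t')\Sigma(dt',ds')g'(s',s)$ belongs to $\cX$. Only times
$t',s'\le\max(t,s)$ contribute to it.

\begin{lemma}\label{l:dyson}
As formal series, $\mathbf g=g^0+g^0\big(\sum_\Gamma\Sigma_\Gamma[\mathbf g]\big)
\mathbf g$, where the sum is over the reduced skeletons.
\end{lemma}

\begin{proof}
Since inputs are ordered, diagrams and two-legged graphs have no automorphisms. So the
decompositions below involve no symmetry factors.

Cut a diagram at every edge which separates its external legs. This gives a chain of
connected two-legged graphs in which $e_*$ belongs to no cut of size two. Hence
$\mathbf g=g^0+g^0\Sigma\mathbf g$, where $\Sigma$ is the sum of $\Sigma_\Gamma[g^0]$
over all such graphs.

In such a graph, call a set of vertices an {\it insertion} if it contains neither $o$
nor $o'$ and exactly two edges leave it. The size of a cut is submodular and is at
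least two. Thus the union of two insertions that meet, or are joined by an edge, is an
insertion. The maximal insertions are therefore disjoint and non-adjacent. Replacing
each of them, together with its two edges, by a single edge gives a skeleton.
Conversely, we get each graph exactly once by replacing the unmarked edges of a
skeleton by arbitrary diagrams. Both operations respect the absence of directed
cycles, since a directed path which enters an insertion leaves it by the other edge.
So $\Sigma$ is the sum of $\Sigma_\Gamma[\mathbf g]$ over all skeletons.

An unmarked loop of a skeleton joins two inputs of a dynamic vertex. By \eqref{mass}
and \eqref{K} its $\mathbf g$-value is $\varrho$. Summing over the loops at a vertex
replaces $W$ by $e^{\varrho\partial_u\partial_v}W=u^mv^{m-1}$. After this only the
reduced skeletons remain.
\end{proof}

A reduced skeleton which consists of two dynamic vertices is called a {\it melon}. Its
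vertices are joined by $p$ unmarked edges and by $e_*$. Let $\Sigma_{\rm mel}$ be the
sum of the melons, and let $\cM^L_t$ be defined by \eqref{M} with $\Lambda^*$ in place
of $\T^d$. Then $\Sigma_{\rm mel}[g]$ has the density
\be\label{mel}
\begin{split}
\Sigma^K_{ab}(t,s)&=c_m\la^2z_az_b\,\cM^L_{t-s}\big(K_{ab}(t,s),K_{ba}(s,t),\dots,
K_{ab}(t,s)\big),\\
\Sigma^{R}_{a}(t,s),\ \Sigma^A_a(t,s)&=-c_m\la^2z_a^2\sum_{j=1}^p\sigma_j\,
\cM^L_{t-s}(\dots).
\end{split}
\ee
In the second line the arguments are those of the first with $b=a$, except for the
$j$-th one. For $\Sigma^R$ it is $R_a(t,s)$ if $j$ is odd and $\tilde R_a(s,t)$ if $j$
is even. For $\Sigma^A$ it is $\tilde R_a(t,s)$ if $j$ is odd and $R_a(s,t)$ if $j$ is
even. Indeed, for $\Sigma^K$ there are $c_m$ matchings. In the other cases, once the
$j$-th input of the later vertex is joined to the output of the earlier one, there are
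$m\,(m-1)!^2=c_m$ ways to complete the graph for odd $j$, and
$(m-1)\,m!\,(m-2)!=c_m$ ways for even $j$.

\section{Main estimates for the diagrams}\label{s:est}

This section is devoted to the following result.

\begin{theorem}\label{t:skel}
There is $c_0=c_0(d,m,B)\in(0,1/2)$ with the following property. Let
$N=\lfloor T^{c_0}\rfloor$ and $L\ge T$. For every fixed $B_1$, uniformly in
$\|g\|\le B_1$ and $|z_1|,|z_2|\le2$,
$$
\sum_\Gamma\|\Sigma_\Gamma[g]\|\le CT^{-c},
$$
where the sum is over the reduced skeletons of order at most $N$ which are not melons.
\end{theorem}

In this section $c$ and $C_1$ denote constants which depend only on $d,m,B$, and may
change from line to line. The constants $C$ may also depend on $\tau_*$ and $B_1$.

\subsection{Dispersive bounds}

Distances on $\Z^d$ and $\Lambda$ are measured in the maximum norm. A function $a$ on
$\Z^d$ or $\Lambda$ is a {\it $t$-atom} if it is supported in a ball of radius $6\br t$,
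the convolution with $a$ has norm at most one in $\ell^2$, and
$$
\|a\|_\infty\le\br t^{-d/3},\qquad\|a\|_3^3\le\br t^{-d/2}.
$$
In particular $\|a\|_2\le1$. Translates and reflections of atoms are atoms.

\begin{lemma}\label{l:atom}
Let $f\in A$ and $t\in\R$, or $f\in A_L$ and $|t|\le\tau_*L$. Then the kernel of
$e^{-it\om}f$ is a linear combination of $t$-atoms whose coefficients have
$\ell^1$-norm at most $C\|f\|$.
\end{lemma}

\begin{proof}
By translation it suffices to take $f=1$. On $\Z^d$ we have
$|G_t(x)|=\prod_j|J_{x^j}(2t)|$. The Bessel functions satisfy the classical bounds
$$
|J_l(2t)|\le C\br t^{-1/4}\big(\br t^{1/3}+\big||l|-2|t|\big|\big)^{-1/4},\qquad
|J_l(2t)|\le|t|^{|l|}/|l|!\,.
$$
By the second bound, the part of $G_t$ outside the ball of radius $6\br t$ has
$\ell^1$-norm at most $C\br t^{-d}$. It is a combination of the atoms
$\br t^{-d}\delta_y$. By the first bound and the unitarity of $e^{-it\om}$, the
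remaining part is a bounded multiple of an atom. The kernel on $\Lambda$ is the
periodization of $G_t$. For $|t|\le\tau_*L$ a ball of radius $6\br t$ covers $\Lambda$
with bounded multiplicity, so the periodization of an atom is a bounded multiple of an
atom.
\end{proof}

Suppose that $\check S$ is supported in a ball of radius $r\ge\br t$. Then the lemma and
the Cauchy--Schwarz inequality give, for the norm of $A$ or $A_L$,
\be\label{cone}
\|e^{it\om}S\|\le Cr^{d/2}\|\check S\|_2 .
\ee

\begin{lemma}\label{l:M}
We have $\|\cM_t(f_1,\dots,f_p)\|_A\le C\br t^{-5/2}\prod\|f_j\|_A$. The same holds for
$\cM_t^L$ and $A_L$ if $|t|\le\tau_*L$.
\end{lemma}

\begin{proof}
The kernel of $e^{-it\om}\cM_t$ is the pointwise product of the kernels of
$e^{-i\sigma_jt\om}f_j$, reflected for even $j$. A product of $p$ atoms has
$\ell^2$-norm at most $\br t^{-(p-1)d/3}$. Now apply \eqref{cone} and note that
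$d/2-4d/3\le-5/2$.
\end{proof}

We will repeatedly use the following consequence of the Cauchy--Schwarz inequality. Let
a graph have two edge-disjoint spanning trees $F_1,F_2$, and let each edge $e=vv'$
carry a function $a_e$ on $\Lambda$. If the site of one vertex is fixed and the others
are summed, then
\be\label{trees}
\sum\prod_e|a_e(x_v-x_{v'})|\le\prod_{e\in F_1\cup F_2}\|a_e\|_2
\prod_{e\notin F_1\cup F_2}\|a_e\|_\infty .
\ee
By the theorem of Nash-Williams and Tutte such trees exist if every cut has at least
four edges; see Appendix~\ref{a:forest}.

\subsection{Three bounds for a skeleton}

Let $\Gamma$ be a reduced skeleton of order $n$ which is not a melon. A {\it dipole} is
a pair of dynamic vertices joined by exactly $2m-2$ unmarked edges. Exactly four edges
leave a dipole. Different dipoles are disjoint, because $2(2m-2)>2m$. Contract every
dipole to a point, and call the vertices of the new graph {\it nodes}. Its cuts still
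have at least four edges. A node is {\it timed} if it is not an initial vertex.

A node is {\it regular} if it is a dipole or an initial vertex of degree four, and is
not incident to $e_*$. Two regular nodes are joined by at most two edges, since
otherwise fewer than four edges would leave their union. A {\it rung} is a regular node
which is joined by double edges to two regular nodes. The graph is connected and has a
non-regular node, so the rungs form disjoint paths. We introduce the following numbers.
\begin{itemize}
\item $n_1$ is the number of dynamic vertices outside the dipoles.
\item $X$ is the total degree of the initial vertices of degree at least six.
\item $\mu$ is the size of a maximal family of disjoint pairs of regular nodes such
that each pair is joined by exactly one edge, and no edge joins two different pairs.
\item $\ell_1,\dots,\ell_s$ are the numbers of rungs in the paths.
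\end{itemize}
We call $q=1+n_1+X+\mu$ the {\it complexity} of $\Gamma$. Finally, let $\kappa_\Gamma$ be
the product of the bounds $(Bj)^{Bj}$ over the initial vertices.

\begin{proposition}\label{p:three}
The quantity $\|\Sigma_\Gamma[g]\|/(C^n\kappa_\Gamma)$ is bounded by each of
$$
{\rm(a)}\ \ T^{-c(1+n_1+X)},\qquad{\rm(b)}\ \ T^{(d+n_1)/2-c\mu},\qquad
{\rm(c)}\ \ T^{(d+n_1)/2}\prod_{i=1}^s\frac1{(\ell_i-1)!}\,.
$$
\end{proposition}

We begin with a reduction common to the three cases. Fix the times of the vertices, and
let $t_e$ be the time difference along an edge $e$. The dynamic vertices contribute at
most $2^nT^{-n/2}$. Expand each unmarked edge by Lemma~\ref{l:atom}, and fix the
relative positions of the legs of each initial vertex. At the cost of the factor
$C^n\kappa_\Gamma$ we may then assume that every vertex has a single site and weight
one, and that every unmarked edge $e$ carries a $t_e$-atom. The bounds below are
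uniform in the atoms.

Let $\Theta$ be the least number such that the unmarked edges with $\br{t_e}\le\Theta$
connect all vertices. Then all time differences are at most $Cn\Theta$, and $\check S$
is supported in a ball of radius $Cn\Theta$. By \eqref{cone} and duality,
\be\label{dual}
\|e^{i(t_o-t_{o'})\om}S\|_{A_L}\le C(n\Theta)^{d/2}\sup_{\|h\|_2\le1}|V(h)| .
\ee
Here $V(h)$ is the sum over sites, with one site fixed, of the product of the functions
on all edges, where $e_*$ carries $h$. If $o=o'$, then $t_o=t_{o'}$ and $\check S$ is
supported at one point. In that case the factor $(n\Theta)^{d/2}$ may be dropped. We
set $\iota=1$ if $o=o'$ and $\iota=0$ otherwise.

\subsection{Proof of bound (a)}

We need the following combinatorial lemma, which is proved in
Appendix~\ref{a:forest}.

\begin{lemma}\label{l:forest}
Let $e_1,e_2$ be two unmarked edges of $\Gamma$. Let $H$ be obtained by contracting
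every dipole whose vertices are not joined by $e_1$ or $e_2$, and let $n'$ be the
number of dynamic vertices left uncontracted. Let $H_0$ be obtained from $H$ by
identifying all initial vertices. Then there are disjoint sets $F_1,F_2,F_3$ of edges of
$H$, not containing $e_1$ or $e_2$, such that $F_1,F_2$ are spanning trees of $H$ and
$F_3$ is a forest in $H_0$ with $e_*\notin F_3$. Moreover, either $F_3$ is a spanning
tree of $H_0$, or $f=|F_3|$ satisfies
\be\label{f}
f\ge\frac{n'-\iota}2,\qquad f\ge\frac23n'-2,\qquad X\le C_1(f+1).
\ee
\end{lemma}

By the definition of $\Theta$ there is a cut all of whose unmarked edges have
$\br{t_e}\ge\Theta$. It contains at least three unmarked edges. Let $e_1,e_2$ be two of
them. There are at most $Cn^2$ possible pairs, so we may fix one. The atoms on $e_1$
and $e_2$ are bounded by $\Theta^{-d/3}$. Together with the factor in \eqref{dual} they
give at most $C^n\Theta^{-\beta}$, where $\beta=1/2$ if $\iota=0$ and $\beta=2$ if
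$\iota=1$.

Take $F_1,F_2,F_3$ from the lemma. A contracted dipole $D$ has at least four internal
edges, with a common time difference $t_D$. Add one of them to $F_1$ and another to
$F_2$. This gives two spanning trees of $\Gamma$. Since $d/3\ge1$, \eqref{trees} bounds
the left-hand side of \eqref{dual} by
\be\label{tw}
C^n\,\Theta^{-\beta}\prod_D\br{t_D}^{-2}\prod_{e\in F_3}\br{t_e}^{-1}.
\ee
We integrate over the times along the forest, recalling that all initial vertices have
time zero. Each $t_D$ contributes a constant, and each edge of $F_3$ contributes
$C\log T$. Each component of the forest without an initial vertex contributes $CT$.

Suppose that $F_3$ spans $H_0$. If $\Gamma$ has an initial vertex, we obtain the bound
$C^nT^{-n/2}(\log T)^n$. If it has none, there is an extra factor $T$, but then $n\ge3$.
In both cases the result is at most $C^nT^{-n/7}$. This proves (a), as
$1+n_1+X\le C_1n$.

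Suppose that $F_3$ does not span $H_0$. Then we can add to it an unmarked edge $e$ and
still have a forest. We use $\Theta^{-\beta}\le(Cn)^\beta\br{t_e}^{-\beta}$, which gains
the factor $T^{-(1+\iota)/2}$ in the integration. The graph $H$ has $(n+n')/2$ vertices
which are not initial. So, with the factor $T^{-n/2}$, we obtain
$$
C^n\,T^{-1/2}\,T^{-\Delta}(\log T)^f,\qquad\Delta=f-\frac{n'-\iota}2 .
$$
By \eqref{f} we have $\Delta\ge0$ and $\Delta\ge f/4-3/2$. Hence $\Delta\ge f/24-1/4$,
and the bound is at most $C^nT^{-1/4-f/25}$. Finally $n_1+X\le n'+X\le C_1(f+1)$. This
proves (a). \qed

\subsection{Proof of bounds (b) and (c)}

Now we use \eqref{dual} with $\Theta\le CT$. The product of the atoms inside a dipole
$D$ has $\ell^1$-norm at most $\br{t_D}^{-2}$. So at the cost of $C^n$ we may fix the
relative position and the relative time of the two vertices of every dipole. Then $V(h)$
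becomes a sum over the sites of the nodes. By \eqref{trees} it is at most one in
absolute value.

Let $\theta_v$ be the latest time of a vertex in the node $v$. There are $(n+n_1)/2$
timed nodes. We regard their times $\theta_v$ as independent and uniform in $I$. It
remains to show that the mean of $\sup_h|V(h)|$ is at most $C^nT^{-c\mu}$, and also at
most $C^n\prod_i1/(\ell_i-1)!$.

\smallskip
{\it Bound (c).} Consider the later vertex of a timed rung. Its output lies on an
unmarked edge. By the support properties of $R$ and $\tilde R$, the integrand vanishes
almost everywhere unless this edge leads to a later node. An initial rung has time zero,
and its neighbours are timed. So along a path of rungs the times have no interior local
maximum: they first decrease and then increase. For a path of $\ell$ rungs the
probability of this is at most $2^\ell/(\ell-1)!$. The paths are disjoint, and (c)
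follows.

\smallskip
{\it Bound (b).} Take the $\mu$ pairs from the definition and fix the sites of all other
nodes. The remaining sum is a product over the pairs of sums
$$
Z(y)=\sum_{x,x'}a_0(x-x')\prod_{i=1}^3a_i(x-y_i)\prod_{i=4}^6a_i(x'-y_i),
$$
where $a_i$ is a $t_i$-atom. Call a pair {\it good} if $|t_i|\ge T^{9/10}$ for
$1\le i\le6$. We claim that for a good pair
\be\label{dom}
|Z(y)|\le CT^{-d/40}\sum_{l=0}^6Z_l(y),
\ee
where each $Z_l$ has the form of $Z$, with non-negative functions of $\ell^2$-norm at
most one in place of the atoms.

For $1\le i\le6$ write $a_i=a_i'+a_i''$, where $a_i'$ is the part of $a_i$ on which
$|a_i|\le T^{-2d/5}$. Then $\|a_i''\|_2^2\le T^{2d/5}\|a_i\|_3^3\le T^{-d/20}$. We replace
the $a_i$ by the $a_i'$ one at a time, and the six errors give $Z_1,\dots,Z_6$. Let $Z'$
be the sum that is left. A product of three $a_i'$ has $\ell^2$-norm at most
$T^{-4d/5}$, and the convolution with $a_0$ is a contraction. Hence $|Z'|\le T^{-8d/5}$.

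Each $a_i$ is supported in a ball of radius $r=6(1+\tau_*)T$. Let $Z_0$ be built from the
$\ell^2$-normalized indicators of the concentric balls of radius $3r$. Since $L\ge T$,
balls of radius $r$ or $3r$ contain between $T^d$ and $CT^d$ points. If $Z'(y)\ne0$, it
has a non-zero term with some $(x_0,x_0')$. All $x,x'$ within distance $r$ of $x_0,x_0'$
then contribute to $Z_0(y)$. Thus $Z_0(y)\ge C^{-1}T^{2d-7d/2}$, and
$|Z'|\le CT^{-d/10}Z_0$. This proves \eqref{dom}.

Suppose that $\mu'$ of the pairs are not good. By \eqref{dom} and \eqref{trees},
$|V(h)|\le(CT^{-d/40})^{\mu-\mu'}$. Choose for each of these $\mu'$ pairs one of its six
outer edges with $|t_e|<T^{9/10}$. The pairs and edges can be chosen in at most $7^\mu$
ways. The chosen edges are distinct and unmarked, so each has a timed end. They
therefore cover at least $\mu'/2m$ timed nodes. After the initial vertices are
identified, they contain a forest with at least $\mu'/4m$ edges. The probability that
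all of them are short is thus at most $(CT^{-1/10})^{\mu'/4m}$. This proves (b). \qed

\subsection{End of the proof of Theorem~\ref{t:skel}}

Take the geometric mean of (a), (b), (c) with the weights
$1-2\vartheta,\vartheta,\vartheta$. For a small $\vartheta=\vartheta(d,m)$ we get
\be\label{one}
\|\Sigma_\Gamma[g]\|\le C^n\kappa_\Gamma\,T^{-cq}\prod_{i=1}^s\big((\ell_i-1)!\big)^{-c}.
\ee
The non-regular nodes have total degree at most $C_1(1+n_1+X)$. A regular node which is
not a rung is adjacent to one of them, or is joined by a single edge to a regular node.
By the maximality in the definition of $\mu$, there are at most $C_1\mu$ nodes of the
second kind. So the nodes other than rungs have total degree at most $C_1q$. Consequently
$$
s\le C_1q,\qquad n\le C_1q+2\sum_i\ell_i,\qquad\kappa_\Gamma\le C^n(C_1q)^{C_1q}.
$$
If each path is shortened to one rung, we get a graph with at most $C_1q$ edges. There
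are at most $(C_1q)^{C_1q}$ such graphs, counted with the kinds of their nodes and a
numbering of the paths. Given such a graph and $\ell_1,\dots,\ell_s$, the skeleton
$\Gamma$ can be recovered in at most $C^n$ ways. The series
$\sum_\ell C^\ell((\ell-1)!)^{-c}$ converges, and $q\le C_1N$. Hence the sum of
\eqref{one} is at most $\sum_{q\ge1}(CN^{C_1}T^{-c})^q$. It remains to choose
$c_0<\min(1/2,c/2C_1)$. \qed

\section{The Dyson equation and the kinetic equation}\label{s:dyson}

From now on $N=\lfloor T^{c_0}\rfloor$, and the constants may depend on $\tau_*$ and on
the solution of \eqref{WKE2}. Let $\Sigma'$ be the sum of the $\Sigma_\Gamma$ from
Theorem~\ref{t:skel}, and let $z=(z_0,z_1,z_2)$. We study the truncated Dyson equation
\be\label{DN}
g=g^0+g^0\big(\Sigma_{\rm mel}[g]+\Sigma'[g]\big)g .
\ee

\begin{theorem}\label{t:dyson}
Under the assumptions of Theorem~B there is $\delta>0$, independent of $\la$ and $L$,
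such that \eqref{DN} has an analytic solution $g(z)\in\cX$ on the domain
$$
\mathcal O=\bigcup_{0\le\alpha\le1}\big\{|z_0|<\delta,\ |z_1-\alpha|<\delta,\
|z_2-\alpha|<\delta\big\}.
$$
It satisfies $\|g(z)\|\le C$, and its Taylor series in $z_1,z_2$ at zero agrees with
$\mathbf g$ up to the total degree $N$. At $z=(0,1,1)$,
\be\label{Kn}
\sup_{t\in I}\|K_{ab}(t,t)-\n_{ab}(t/T)\|_{A_L}=o(1).
\ee
\end{theorem}

\subsection{The linear equation}

Let $g$ lie in a fixed ball of $\cX$, and let $|z_0|,|z_1|,|z_2|\le2$. By
Lemma~\ref{l:M} the density of $\Sigma=\Sigma_{\rm mel}[g]$ is bounded by
$CT^{-1}\br{t-s}^{-5/2}$. Set
$$
\Phi_0(g,z)=\cG=\sum_{j\ge0}g^0(\Sigma g^0)^j .
$$
By the block structure, each entry of the $j$-th term is a sum of products of the
following form: some factors $\Sigma^R$, then at most one factor $\Sigma^K$ or $K^0$,
then some factors $\Sigma^A$. Hence the larger of the two times of the successive
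factors $\Sigma$ first decreases and then increases. So the $j$-th term is bounded by
$C^{j+1}/j!$, and $\Phi_0$ is analytic and bounded. By Theorem~\ref{t:skel} the map
$$
\Phi(g,z)=\sum_{j\ge0}\cG\,(\Sigma'[g]\,\cG)^j
$$
is analytic as well, and $\|\Phi-\Phi_0\|=o(1)$. Its fixed points solve \eqref{DN}.

The derivative $D=D_g\Phi_0$ is given by $Dh=\cG\,(D_g\Sigma_{\rm mel}\,h)\,\cG$. Let
$|h|_t$ be the supremum of $\|h\|$ over $[0,t]^2$. By \eqref{mel},
$|Dh|_t\le CT^{-1}\int_0^t|h|_s\,ds$. Therefore $\|D^j\|\le C^j/j!$, and
\be\label{inv}
\|(1-D)^{-1}\|\le C .
\ee

\subsection{An approximate fixed point}

For $0\le\alpha\le1$ write $t'=\alpha^2t/T$ and $s'=\alpha^2s/T$. Define
$g^\alpha_*\in\cX$ by
\begin{gather*}
R_a(t,s)=1_{t\ge s}\exp\Big(-\int_{s'}^{t'}\gamma(\n_{aa}(\tau))\,d\tau\Big),\qquad
\tilde R_a(t,s)=\overline{R_a(s,t)},\\
K_{ab}(t,s)=R_a(t,s)\,\n_{ab}(s')\ \ (t\ge s),\qquad
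K_{ab}(t,s)=\n_{ab}(t')\,\tilde R_b(t,s)\ \ (t\le s).
\end{gather*}
The map $\alpha\mapsto g_*^\alpha$ is bounded and Lipschitz, uniformly in $\la$ and $L$.

\begin{lemma}\label{l:app}
Uniformly in $\alpha$, $\|\Phi_0(g_*^\alpha,(0,\alpha,\alpha))-g_*^\alpha\|=o(1)$.
\end{lemma}

\begin{proof}
Write $g_*=g_*^\alpha$ and $\Sigma=\Sigma_{\rm mel}[g_*]$. Let $\Sigma_*$ be the measure
$\alpha^2T^{-1}\delta(t-s)\,dt\,ds$, multiplied by the matrix whose blocks
$\Sigma^K_{ab},\Sigma^R_a,\Sigma^A_a$ are
$$
\eta(\n_{ab}(t')),\qquad-\gamma(\n_{aa}(t')),\qquad-\overline{\gamma(\n_{aa}(t'))}.
$$
Differentiating in $t$ and using \eqref{WKE2}, one checks that
$g_*=g^0+g^0\Sigma_*g_*$ if $K^0_{ab}$ is replaced by $\n_{ab}^{in}$. With the true
$K^0$ this holds up to $o(1)$.

By \eqref{eta}, the matrix above equals $\int_\R Y(t,r)\,dr$, where $Y(t,r)$ is formed
from the integrands $\cM_r$ evaluated at $\n_{ab}(t')$. For the block $\Sigma^A$ we use
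here that $\bar\gamma$ is given by the integral over $r<0$. We have
$\|Y(t,r)\|\le C\br r^{-5/2}$. We claim that $\Sigma$ differs by $o(1)$ in total
variation from $\alpha^2T^{-1}Y(t,t-s)\,dt\,ds$.

To see this, first replace in \eqref{mel} the arguments $K$ by the corresponding entries
of $\n(t')$, and replace $R,\tilde R$ by $1$ on their supports. Each argument changes by
$O(|t-s|/T)$, so the total error is $O(1/T)$. Next replace $\cM^L_r$ by $\cM_r$. For a
fixed $r$ and large $L$ these coincide if all the $e^{-i\sigma_jr\om}f_j$ are
trigonometric polynomials. By density and Lemma~\ref{l:M}, their difference tends to
zero in $A_L$, uniformly on compact subsets of $A^p$. The claim follows by dominated
convergence in $r$.

The function $s\mapsto1_I(s)g_*(s,s_1)$ has total variation at most $C$ for every $s_1$.
Hence
$$
\frac1T\int_I\Big\|\int_IY(t,t-s)g_*(s,s_1)\,ds-\int_\R Y(t,r)\,dr\;g_*(t,s_1)\Big\|\,dt
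\le\frac CT\int_\R\frac{|r|\,dr}{\br r^{5/2}} .
$$
So $e=g_*-g^0-g^0\Sigma g_*=o(1)$. It remains to note that $g_*-\cG=e+\cG\Sigma e$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:dyson}}

Fix $\alpha$, and let $D$ be the derivative of $\Phi_0$ at
$(g_*^\alpha,(0,\alpha,\alpha))$. Consider the map
$$
g\mapsto g-(1-D)^{-1}\big(g-\Phi(g,z)\big).
$$
By \eqref{inv}, Lemma~\ref{l:app} and the Cauchy estimates, there are constants
$\delta\ll\delta_1$ such that this map is a contraction of the ball
$\|g-g_*^\alpha\|\le\delta_1$ for all $z$ in the polydisc of radius $\delta$ around
$(0,\alpha,\alpha)$. The fixed point is analytic in $z$ and lies within $C\delta+o(1)$
of $g_*^\alpha$. Since $g_*^\alpha$ is Lipschitz in $\alpha$, for small $\delta$ these
local solutions agree on the overlaps, by uniqueness. At $z=(0,1,1)$ the solution is
$g_*^1+o(1)$, which gives \eqref{Kn}.

Finally, $\Sigma_\Gamma$ is homogeneous of degree $n\ge1$ in $(z_1,z_2)$. So \eqref{DN}
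determines the Taylor coefficients of $g$ recursively. Up to the degree $N$ this
recursion is the one in Lemma~\ref{l:dyson}. \qed

\section{Approximate solutions and proofs of the main results}\label{s:approx}

We call a quantity {\it negligible} if it is $O(L^{-j})$ for every $j$. By \eqref{lim},
$\frac12\log^2L\le N\le L^{1/2}$. In particular $e^{-cN}$ is negligible.

\subsection{A new expansion parameter}

With $\delta$ from Theorem~\ref{t:dyson}, let
$$
\phi(\zeta)=-\frac\delta4\log\big(1-(1-e^{-4/\delta})\zeta\big).
$$
This function is analytic near the closed unit disc and has real Taylor coefficients.
Moreover $\phi(0)=0$ and $\phi(1)=1$, and $\phi$ maps the closed disc into the
$\delta/2$-neighbourhood of $[0,1]$. So $(z_0,\phi(\zeta),\phi(\zeta'))\in\mathcal O$ if
$|z_0|<\delta$ and $(\zeta,\zeta')$ lies in a fixed open set $\cD\subset\C^2$, which
contains all the points $(\zeta,\zeta)$ and $(\zeta,\bar\zeta)$ with $|\zeta|\le1$.

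Substitute $z_a=\phi(\zeta)$ in the formal solution of \eqref{cplx}:
$$
(u_a^+,u_a^-)(t)=\sum_{n\ge0}\mathbf U_{a,n}(t)\zeta^n,\qquad
\mathbf U_{a,n}=(U_{a,n},\bar U_{a,n}).
$$
Let $P_{a,n}(t)$ be the Jacobian matrix of $\mathbf U_{a,n}(t)$ with respect to
$(\xi_a^+,\xi_a^-)$. The set $\cD$ need not contain the unit bidisc, so the Cauchy
estimates do not show that these coefficients decay. Positivity does, by the next lemma.
It is a finite-order version of the continuation of positive definite kernels from a
neighbourhood of the diagonal (cf.\ \cite{Br}), and is proved in Appendix~\ref{a:pos}.

\begin{lemma}\label{l:pos}
Let $\cD\subset\C^2$ be an open set containing $\{(\zeta,\bar\zeta):|\zeta|\le1\}$. There
are $C,c>0$, depending only on $\cD$, with the following property. Let $N\ge2$, and let
$F$ be analytic in $\cD$ with $|F|\le1$. Suppose that its Taylor coefficients at zero
satisfy $F_{ij}=\br{V_i,V_j}$ for $i+j\le N$, where the $V_i$ are vectors in a Hilbert
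space. Then $\|V_n\|\le N^Ce^{-cn}$ for $n\le cN$.
\end{lemma}

The pair $(\xi_a,\xi_a)$ is admissible, and all entries of its kinetic solution equal
$\n_{aa}$. We take $\delta$ so small that Theorem~\ref{t:dyson} applies to these two pairs
as well as to $(\xi_1,\xi_2)$. For the pair $(\xi_a,\xi_a)$ consider $\check K_{12}(t,t;0)$
at the point $(z_0,\phi(\zeta),\phi(\zeta'))$. At $z_0=0$ this function and its
$z_0$-derivative are bounded in $\cD$. By \eqref{K} and \eqref{z0}, their Taylor
coefficients with $i+j\le N$ are the scalar products of the random variables
$U_{a,i}(t,x)$ and of their gradients, respectively. So Lemma~\ref{l:pos} gives
\be\label{L2}
\E\|\mathbf U_{a,n}(t)\|^2+\E\|P_{a,n}(t)\|^2\le L^Ce^{-4cn},\qquad
t\in I,\quad n\le M:=\lfloor cN\rfloor .
\ee
Here and below matrices are measured in the Hilbert--Schmidt norm. We define the
{\it approximate solutions}
$$
U_a(t)=\sum_{n\le M}U_{a,n}(t).
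$$

\begin{lemma}\label{l:spec}
Uniformly in $t\in I$, we have
$\|\E\,\hat U_a(t)\overline{\hat U_b(t)}-\n_{ab}(t/T)\|_{A_L}=o(1)$, and
$\E\|U_a(t)\|^2-\E\|\xi_a\|^2$ is negligible.
\end{lemma}

\begin{proof}
Expand both expectations in $U_{a,i}$ and $U_{b,j}$. By \eqref{L2} the terms with $i+j>M$
are negligible. The second assertion now follows from \eqref{mass}. In the first, the terms
with $i+j\le M$ add up to the value at $\zeta=1$ of the Taylor polynomial of degree $M$ of
$K_{ab}(t,t)$, taken at $z=(0,\phi(\zeta),\phi(\zeta))$. This function is analytic and
bounded in a fixed disc of radius larger than one. So at $\zeta=1$ it differs negligibly
from its Taylor polynomial, and we conclude by \eqref{Kn}.
\end{proof}

\subsection{Comparison with the exact solution}

In this subsection we omit the index $a$.

\begin{proposition}\label{p:true}
We have $\sup_{t\in I}\E\|u(t)-U(t)\|^2\le CL^{-4d}$.
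\end{proposition}

\begin{proof}
{\it Step 1: a good event.} By \eqref{L2} and the Markov inequality, there is an event
$\mathcal E$ of probability at least $1-L^{-10d}$ on which
$$
\int_I\big(\|\mathbf U_n\|^2+\|P_n\|^2\big)\,dt\le L^Ce^{-4cn}\qquad\text{for all }n\le M .
$$
Taking $n=0$ shows that $\|\xi\|\le L^C$ on $\mathcal E$. We claim that on $\mathcal E$
\be\label{sup}
\|\mathbf U_n(t)\|+\|P_n(t)\|\le L^Ce^{-2cn},\qquad t\in I,\quad n\le M .
\ee
For $|\zeta|\le L^{-C}$, Picard iteration solves \eqref{cplx} for complex $t$ within
distance $2$ of $I$. It bounds the solution and its Jacobian by $L^C$. So $\mathbf U_n$ and
$P_n$ are bounded there by $L^{C(n+1)}$. On a unit subinterval of $I$ they therefore differ
from their Taylor polynomials of degree $L$ at the midpoint by at most
$4^{-L}L^{C(n+1)}\le e^{-2cn}$. A polynomial of degree $L$ on a unit interval is bounded by
$L+1$ times its $L^2$-norm. This gives \eqref{sup}.

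{\it Step 2: the residuals.} We work on $\mathcal E$. Write \eqref{cplx} as
$\dot{\mathbf u}=J\nabla H_z(\mathbf u)$, where $H_z$ is a polynomial and
$J=\left(\begin{smallmatrix}0&-i\\ i&0\end{smallmatrix}\right)$. Note that $J^2=1$ and
$J^\top=-J$. Put $\mathbf U(t,\zeta)=\sum_{n\le M}\mathbf U_n(t)\zeta^n$. The residual
$\dot{\mathbf U}-J\nabla H_{\phi(\zeta)}(\mathbf U)$ is minus the part of degree greater than
$M$ of the Taylor series of $J\nabla H_{\phi(\zeta)}(\mathbf U(t,\zeta))$. We may assume $c$
so small that $\phi$ is analytic for $|\zeta|\le e^c$. By \eqref{sup}, the last function is
bounded by $L^C$ in this disc. Hence the residual at $\zeta=1$ is negligible. The same
argument applies to the linearized equation. So, setting $\zeta=1$ and $P=\sum_{n\le M}P_n$,
we have
$$
\dot{\mathbf U}\approx J\nabla H_1(\mathbf U),\qquad\dot P\approx\mathcal AP,\qquad
\mathcal A=J\nabla^2H_1(\mathbf U),\qquad P(0)=1,
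$$
where $\approx$ means equality up to a negligible term. The Hessian is symmetric, so
$Q=JP^\top J$ satisfies $\dot Q\approx-Q\mathcal A$. Hence $QP\approx1$ on $I$, and both $Q$
and $Q^{-1}=P(QP)^{-1}$ are bounded by $L^C$.

{\it Step 3: stability.} Let $w=(u,\bar u)-\mathbf U$, so that $w(0)=0$. As long as
$\|w\|\le1$,
$$
\Big\|\frac d{dt}(Qw)\Big\|\le L^C\|w\|^2+\text{a negligible term}.
$$
Thus $\sup_{[0,t]}\|w\|$ is at most $L^C\sup_{[0,t]}\|w\|^2$ plus a negligible term. By
continuity in $t$, $w$ is negligible on $I$, uniformly on $\mathcal E$.

{\it Step 4: the bad event.} Since $\|u(t)\|=\|\xi\|$, Step 3 gives
$\E1_{\mathcal E}\|U\|^2\approx\E1_{\mathcal E}\|\xi\|^2$. By Lemma~\ref{l:spec} the same
relation holds for the complement $\mathcal E^c$. By (H2), $\E\|\xi\|^4\le CL^{2d}$. So both
$\E1_{\mathcal E^c}\|u\|^2$ and $\E1_{\mathcal E^c}\|U\|^2$ are at most $CL^{d-5d}$.
\end{proof}

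\subsection{Proof of Theorems A and B}

The kernel of $\E\,\hat u_a\overline{\hat u_b}$ at a point $x$ is
$L^{-d}\,\E\sum_yu_a(x+y)\bar u_b(y)$, and similarly for $U_a,U_b$. By the Cauchy--Schwarz
inequality and Proposition~\ref{p:true},
$$
\big\|\E\,\hat u_a\overline{\hat u_b}-\E\,\hat U_a\overline{\hat U_b}\big\|_{A_L}
\le CL^{d/2-2d}
$$
uniformly on $I$. Together with Lemma~\ref{l:spec} this proves Theorem~B. Theorem~A is the
case $\xi_1=\xi_2$, since the norm of $A_L$ dominates the supremum norm. \qed

\subsection{Proof of Corollary~\ref{c:chaos}}

The pair is admissible, with $\n^{in}_{aa}=\varrho$ and
$\n^{in}_{12}=(1-\varepsilon)\varrho$. Since $\sum_j\sigma_j=1$, we have
$2\operatorname{Re}\gamma(\varrho)=\varrho^{p-1}\eta(1)$. So $\n_{aa}\equiv\varrho$, and
$\n_{12}=\varrho(1-y)$, where $y$ is real and
$$
\partial_\tau y=\varrho^{p-1}\big(\eta(1)(1-y)-\eta(1-y)\big),\qquad y(0)=\varepsilon .
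$$
Zero is an equilibrium of this equation in $A$. So for a given $\tau$ and small
$\varepsilon$ the solution exists on $[0,\tau]$, and
$y(\tau)=\varepsilon e^{\tau\mathcal L}1+O(\varepsilon^2)$, where
$$
\mathcal Ly=\varrho^{p-1}\Big(c_m\sum_{j=1}^p\int_\R\cM_t(1,\dots,1,y,1,\dots,1)\,dt
-\eta(1)y\Big).
$$
By Theorem~B the double limit in the corollary equals $\br{1,e^{\tau\mathcal L}1}$, with the
scalar product of $L^2(\T^d)$.

The operator $\mathcal L$ is bounded in $L^2$, because $\|G_t\|_\infty^{p-1}$ is integrable
in $t$. It is symmetric: for even $j$ we exchange $k$ and $k_j$ in \eqref{M}, and for odd $j$
we exchange the two groups of $m$ wave vectors and replace $t$ by $-t$. Finally
$\br{1,\mathcal L1}=(p-1)\varrho^{p-1}\int\eta(1)\,dk=(p-1)\nu_0$. Jensen's inequality for the
spectral measure of the vector $1$ completes the proof. \qed

\appendix

\section{Proof of Lemma~\ref{l:forest}}\label{a:forest}

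We use the matroid union theorem of Nash-Williams and Edmonds \cite[Chapter 42]{Sch}.

\begin{theorem}\label{t:union}
Let $M_1,\dots,M_l$ be matroids on a finite set $E$, with rank functions $r_i$. The unions
$I_1\cup\dots\cup I_l$, where $I_i$ is independent in $M_i$, are the independent sets of a
matroid. Its rank is $\min_{Y\subset E}\big(|E\setminus Y|+\sum_ir_i(Y)\big)$.
\end{theorem}

Let $\nu$ be the number of vertices of $H$, and let $E$ be its set of edges other than
$e_1,e_2$. Let $r$ and $r_0$ be the rank functions of the graphic matroids of $H$ and $H_0$.
For $Y\subset E$ let $\cP$ be the partition of the vertices of $H$ into the components of
$Y$. For $P\in\cP$ let $\deg P$ be the number of edges of $H$ which leave $P$. Then
$r(Y)=\nu-|\cP|$. If $|\cP|\ge2$, then $\deg P\ge4$ for all $P$, and
\be\label{cross}
|E\setminus Y|\ge\frac12\sum_{P\in\cP}\deg P-2 .
\ee
So $|E\setminus Y|+2r(Y)\ge2(\nu-1)$ for every $Y$, and $E$ contains two disjoint spanning
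trees. The same argument proves the statement after \eqref{trees}.

Now apply Theorem~\ref{t:union} to the rank functions $r$, $r$ and
$r_3(Y)=r_0(Y\setminus\{e_*\})$. Take disjoint independent sets $F_1,F_2,F_3$ of maximal total
size. Extend $F_1\cup F_2$ to a base of the union of the first two matroids, and remove from
$F_3$ the edges used for this. The total size does not decrease. So we may assume that
$F_1,F_2$ are spanning trees.

Let $Y$ attain the minimum. If $e_*\in Y$, then $e_*$ lies on a cycle in $Y$, since otherwise
removing it would decrease the minimized expression. Hence $r_3(Y)=r_0(Y)=\sum_Pr_0(P)$. Here
$r_0(P)$ is the number of non-initial vertices of $P$, minus one if $P$ has no initial vertex.
If $|\cP|=1$, we get $f\ge r_0(Y)$, and $F_3$ spans $H_0$. Otherwise \eqref{cross} gives
$$
f\ge\sum_{P\in\cP}w(P),\qquad w(P)=\frac12\deg P-2+r_0(P)\ge0 .
$$

Let $n'(P)$ be the number of uncontracted dynamic vertices in $P$. If $\deg P\ge6$, or if $P$
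contains any other vertex, then $w(P)\ge n'(P)$. In the remaining case $w(P)=n'(P)-1$. This is
at least $\frac23n'(P)$ unless $n'(P)\le2$, which leaves two exceptions.
\begin{itemize}
\item $P$ is a single dynamic vertex and $\deg P=4<2m$. Then it carries the loop $e_*$, so
$\iota=1$. Here $w(P)=0$.
\item $P$ consists of two dynamic vertices and $\deg P=4$. Then either both ends of $e_*$ lie
in $P$, or $P$ is an uncontracted dipole and contains $e_1$ or $e_2$. Here $w(P)=1$.
\end{itemize}
There are at most three exceptional parts, and at most $\iota$ of the first kind. This gives
the first two inequalities in \eqref{f}.

For the third, let $P$ contain an initial vertex. An unmarked edge never joins two initial
vertices. So the total degree of the initial vertices of $P$ is at most
$\deg P+2m\,r_0(P)+2\le C_1(w(P)+1)$. If $w(P)=0$ and $e_*$ is not inside $P$, then $P$ is a
single initial vertex of degree four, which does not contribute to $X$. Summing over the
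other parts, we get $X\le C_1(f+1)$. \qed

\section{Proof of Lemma~\ref{l:pos}}\label{a:pos}

Choose $\epsilon>0$ such that $\cD$ contains the closed bidiscs of radius $3\epsilon$ centred
at all $(\zeta,\bar\zeta)$ with $|\zeta|\le1$. Call $r>0$ {\it attainable} if there are $C_r$
and $c_r\in(0,1/2]$, depending only on $\cD$ and $r$, such that the assumptions of the lemma
imply
$$
\|V_n\|\le N^{C_r}r^{-n}\qquad\text{for }n\le c_rN .
$$
Since $\|V_n\|^2=F_{nn}$, the Cauchy estimate shows that $3\epsilon$ is attainable. We prove
that if $r\in[3\epsilon,1]$ is attainable, then so is $r+\epsilon$. After finitely many steps
this gives an attainable $r>1$, which is the assertion.

Let
$$
V(\zeta)=\sum_{n\le c_rN}V_n\zeta^n,\qquad
F_1(\zeta,\zeta')=\sum_{i,j\le c_rN}\br{V_i,V_j}\zeta^i\zeta'^j,\qquad s=r-2\epsilon .
$$
For $l=1,2$ let $\cD_l$ be the union of the open bidiscs of radius $l\epsilon$ centred at the
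points $(\zeta,\bar\zeta)$ with $|\zeta|\le s$. The connected set $\cD_2$ lies in $\cD$ and in
the bidisc of radius $r$ around zero. So $|F-F_1|\le N^C$ in $\cD_2$. The function $F-F_1$ has
no Taylor terms of total degree at most $c_rN$. By the Schwarz lemma it is bounded by
$N^C2^{-c_rN}$ in the bidisc of radius $\epsilon$ around zero. Applying the three circles
theorem along finitely many chains of bidiscs, we obtain
$$
|F-F_1|\le N^Ce^{-cN}\qquad\text{in }\cD_1 .
$$

Let $|\zeta|=s$. The Taylor coefficient of $F_1$ of order $(j,j)$ at $(\zeta,\bar\zeta)$ is
$\|V^{(j)}(\zeta)/j!\|^2$. The Cauchy estimates for $F$ and for $F-F_1$ give
$$
\|V^{(j)}(\zeta)/j!\|^2\le(3\epsilon)^{-2j}+\epsilon^{-2j}N^Ce^{-cN}\le N^C(3\epsilon)^{-2j}
$$
for $j\le c'N$, where $c'\in(0,c_r]$ is small. The Cauchy formula on the circle $|\zeta|=s$
now yields
$$
\binom nj s^{n-j}(3\epsilon)^j\,\|V_n\|\le N^C,\qquad j\le n\le c'N .
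$$
Summing over $j$, we get $(s+3\epsilon)^n\|V_n\|\le N^C$. Since $s+3\epsilon=r+\epsilon$, the
proof is complete. \qed

\end{document}
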